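\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\be}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\OAT}{\mathsf{OR}\circ\mathsf{AND}\circ\mathsf{THR}}
\newcommand{\AOT}{\mathsf{AND}\circ\mathsf{OR}\circ\mathsf{THR}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{An exponential lower bound for depth-three circuits with threshold gates at the bottom}
\author{Claude}
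\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How many polytopes, with how many facets, does it take to carve out the pairs $(x,y)\in\{0,1\}^n\times\{0,1\}^n$ with odd inner product? Equivalently, how large is the smallest OR of ANDs of linear threshold functions that computes inner product modulo $2$? To our knowledge, no superpolynomial lower bound for such circuits was known for any function in NP, even with majority gates at the bottom. We prove that, for large $n$ and arbitrary real weights, inner product requires more than $2^{n^{1/70}}$ gates. The proof develops the two-step perturbation that Sauermann and Xu introduced for hypercube edge slicing.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{threshold gate} tests a linear inequality with real coefficients on Boolean inputs. An $\OAT$ circuit is an OR of ANDs of threshold gates, so it accepts the vertices of the hypercube that lie in a union of polytopes. The dual $\AOT$ circuits accept the complements of such sets. We study both models for the inner product function $\IP_n(x,y)=\ang{x,y}\bmod 2$, where $x,y\in\{0,1\}^n$.

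Exponential lower bounds have long been known for the neighbouring models. They hold for a single polytope \cite{Jer}, for depth-three circuits with only AND and OR gates \cite{Has}, for depth-two circuits with majority gates at the bottom \cite{HMPST,For}, and for decision lists of threshold gates \cite{TuV}. Hansen and Podolskii \cite{HP} proved exponential bounds for max-plus polynomial threshold functions. These form a subclass of $\OAT$ that is closely related to nearest neighbour classifiers \cite{DPR}.

For the full class, much less was known. Parity is of no use here, because it is a union of linearly many layers of the hypercube. Kane's bound on average sensitivity \cite{Kane} shows that a polytope with $m$ facets that contains only odd vertices of $\{0,1\}^n$ has density $O(\sqrt{\log m/n})$, and this can give only a polynomial bound. The lower bounds of Kane and Williams \cite{KW} for depth three are also polynomial. Superpolynomial bounds are known for functions in much larger complexity classes, such as $\mathsf{E}^{\mathsf{NP}}$ and nondeterministic quasi-polynomial time \cite{ACW,MW}. We are not aware of one for any function in NP, even if all bottom gates are majority gates.

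We prove an exponential lower bound for inner product.

\begin{theorem}\label{thm:main}
For all large $n$, every $\OAT$ circuit and every $\AOT$ circuit computing $\IP_n$ has more than $2^{n^{1/70}}$ gates.
\end{theorem}

The usual depth-three circuit for $\IP_n$ has size $2^{O(\sqrt n)}$, so the optimal size is $2^{n^{\Theta(1)}}$. We have not tried to optimize the exponent. As in the work of Paturi, Pudl\'ak and Zane \cite{PPZ} on circuits without threshold gates, we show that each gate of the middle layer accepts very few inputs. The inequalities may even depend on $y$ in an arbitrary way.

\begin{theorem}\label{thm:polytope}
Let $n$ be large and $D=\lfloor n^{1/70}\rfloor$. Let $\cA\subseteq\R^n$ be a set of at most $e^D$ vectors, and for each $a\in\cA$ let $b_a\colon\{0,1\}^n\to\R$ be any function. If $\IP_n$ is constant on
\[P=\big\{(x,y)\in\{0,1\}^n\times\{0,1\}^n \ \big|\ \ang{a,x}\le b_a(y)\text{ for all }a\in\cA\big\},\]
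then $|P|<e^{-D}4^n$.
\end{theorem}

\subsection{Paper organization}
Section~\ref{sec:overview} explains the ideas and where they come from. Section~\ref{sec:prelim} introduces our random perturbations and their basic properties. In Section~\ref{sec:main} we reduce both theorems to Proposition~\ref{prop:key}, which is proved in Section~\ref{sec:key}. The appendices contain the proofs of the auxiliary statements.

\section{Proof Overview}\label{sec:overview}

Fix $y$, and let $K\subseteq\{0,1\}^n$ be the corresponding section of $P$. We want two vertices of $K$ whose inner products with $y$ have different parities. In particular, none of the given hyperplanes may separate them.

The hypercube slicing problem asks for something similar, namely an edge that no hyperplane of a given family cuts. Yehuda and Yehudayoff \cite{YY} and Klein \cite{Klein} find such an edge by rounding a point that is far from most of the hyperplanes. Sauermann and Xu \cite{SX} added a feedback step. They sample a point, record the hyperplanes that turn out to be close, and perturb the point again along the normals of the recorded hyperplanes only. (See \cite{slice} for later progress on slicing.) This feedback step is the idea we take from \cite{SX}. We repeat it until there is no hyperplane left to record.

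Two things are different in our setting. There are exponentially many hyperplanes, so we cannot estimate the effect of a push on each of them separately, as is done in \cite{SX}. Also, $K$ may lie inside a hyperplane, so some hyperplanes cannot be escaped and have to be hit exactly. In return, we know that $K$ is dense, and we can use its local density to measure progress.

We keep a base vertex and a list of rounded normals. We add to the base vertex a sparse random vector $Z$, conditioned on its inner products with the listed normals, and consider the conditional probability of landing in $K$. Suppose that these inner products are all zero, and that the base vertex violates an inequality with normal $a$. Near a typical vertex, $\ang{a,Z}$ is almost symmetric, so about half of the outcomes violate this inequality too. Adding $a$ to the list therefore almost doubles the conditional density of $K$. The density starts at about $e^{-D}$, so this can happen only $O(D)$ times.

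After a normal has been added, the prescribed inner products are no longer zero. We restore this property in two steps. The first is a random push in the direction of the listed normals, which brings the base vertex close to the prescribed values without lowering the density. The second is a much smaller random correction $W$, which attains these values exactly. The correction is so small that it is hidden by the noise $Z$. Hence almost every outcome of $W$ keeps the density nearly maximal, and so gives a vertex of $K$. On the other hand, there are far fewer possible lists than vectors $y$. For a typical $y$, the parity of $\ang{W,y}$ is therefore almost unbiased, which yields the two vertices we want.

We organize this density increment by choosing an extremal configuration, in the spirit of Bang's lemma \cite{Bang}. To hit the prescribed values exactly, we must discard some exceptional coordinates. This step plays the role of the matrix decomposition of \cite{YY}, but it uses tools from inverse Littlewood--Offord theory, namely the Fourier method of Hal\'asz \cite{Hal} and dissociated sets as in Tao and Vu \cite{TV}. The second moment argument that hides $W$ is of the kind used by Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

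\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Notation.} Logarithms are natural, and $H$ denotes Shannon entropy. The standard basis of $\R^n$ is $\be_1,\dots,\be_n$. For $J\subseteq[n]=\{1,\dots,n\}$, we regard $\R^J$ and $\Z^J$ as the sets of vectors supported on $J$. For a vector $z$, we write $|z|$ for the vector of absolute values, and we compare vectors coordinatewise. Throughout, $n$ is large, and all $O(\cdot)$ and $o(\cdot)$ terms are uniform in the other data. We fix the parameters
\[D=\lfloor n^{1/70}\rfloor,\quad h=D\log^2n,\quad r=\lceil 2h\rceil,\quad \Lambda=r\log n+1,\quad k=D^5,\quad s_0=D^{29}.\]
Thus $h$, $r$ and $\Lambda$ are all $D^{1+o(1)}$.

\begin{definition}[Distribution $\mu^\sigma_{J,s}$]
Let $\sigma\in\{\pm1\}^n$, $J\subseteq[n]$ and $0\le s\le s_0$. We write $Z\sim\mu^\sigma_{J,s}$ if $Z=\sum_{i\in J}\sigma_iN_i\be_i$, where the $N_i$ are independent Poisson variables of mean $s/n$.
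\end{definition}

The sum of independent samples from $\mu^\sigma_{J,s}$ and $\mu^\sigma_{J,s'}$ has distribution $\mu^\sigma_{J,s+s'}$. The Chernoff bound gives
\begin{equation}\label{eq:tail}
\P[\|Z\|_1>2t]\le e^{-t/3}\qquad\text{for all }t\ge s.
\end{equation}
If $x\in\{0,1\}^n$ and $\sigma_i=1-2x_i$, then $x+Z$ arises from $x$ by flipping the coordinates in $\supp Z$, provided that no $N_i$ exceeds $1$.

\begin{definition}
For a subspace $R\subseteq\R^n$, let $G\subseteq(\R/2\pi\Z)^n$ be the annihilator of $R\cap\Z^n$, with its Haar probability measure. Define
\[\rho(R,J,s)=\int_G\exp\Big(-\frac sn\sum_{i\in J}(1-\cos\theta_i)\Big)\,d\theta.\]
For $\xi\in\Z^n$, let $\|\xi\|_{R,J,s}=\big(\E|1-e^{\ii\ang{\theta,\xi}}|^2\big)^{1/2}$, where $\theta\in G$ has density proportional to the above integrand.
\end{definition}

The function $\|\cdot\|_{R,J,s}$ is even and satisfies the triangle inequality. The quantity $\rho(R,J,s)$ controls the probabilities of the cosets of $R$. The next three lemmas are proved in Appendix~\ref{app:prob}.

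\begin{lemma}\label{lem:fourier}
Let $\rho=\rho(R,J,s)$, $\xi\in\Z^n$ and $Z\sim\mu^\sigma_{J,s}$.
\begin{enumerate}
\item[(a)] For all $\sigma$ and all $T\in\Z_{\ge0}^n$, we have $\P[Z\in\xi+R\text{ and }|Z|\ge T]\le(s/n)^{\|T\|_1}\rho$.
\item[(b)] Averaging over a uniformly random $\sigma$, we have $\E_\sigma\P[Z\in\xi+R]\ge\big(1-\frac12\|\xi\|_{R,J,s}^2-s^2/n\big)\rho$.
\item[(c)] For $0<s'\le s$, we have $\rho(R,J,s')\le\rho^{s'/s}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:conc}
Let $\rho>0$. Suppose that the Fourier coefficients of $\varphi\colon\{\pm1\}^n\to\R$ satisfy $|\widehat\varphi(T)|\le\rho\,(s_0/n)^{|T|}$ for all nonempty $T\subseteq[n]$. Then $|\varphi-\E\varph|\le\rho/D$ on all but an $e^{-D^8}$ fraction of $\{\pm1\}^n$.
\end{lemma}

\begin{lemma}\label{lem:hide}
Let $W\in\Z^J$ be a random vector with $W_i\in\{0,\sigma_i\}$ for all $i$. Suppose that $\P[T\subseteq\supp W]\le(m/n)^{|T|}$ for all $T\subseteq[n]$. If $U\sim\mu^\sigma_{J,s}$ is independent of $W$, with $s>0$, then the total variation distance between $W+U$ and $U$ is at most $(e^{m^2/s}-1)^{1/2}$.
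\end{lemma}

Finally, we use a classical inequality of Littlewood--Offord type. For a real random variable $Y$ and $\lambda>0$, write $Q(Y,\lambda)=\sup_t\P[t\le Y\le t+\lambda]$.

\begin{theorem}[Kolmogorov--Rogozin \cite{Rog}]\label{thm:KR}
There is an absolute constant $C$ such that all independent real random variables $Y_1,\dots,Y_M$ satisfy
\[Q(Y_1+\dots+Y_M,\lambda)\le C\Big(\sum_{l=1}^M\big(1-Q(Y_l,\lambda)\big)\Big)^{-1/2}.\]
\end{theorem}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:polytope}}\label{sec:main}

Fix $\cA\subseteq\R^n$ with $|\cA|\le e^D$. We first describe all the lists of normals that the argument may use. It is important that they depend only on $\cA$.

For $a\in\cA$, let $\cT(a)=\{|\ang{a,z}| : z\in\Z^n,\ \|z\|_1\le4k\}$. For $\tau\in\cT(a)$, define the \emph{rounded normal} $v(a,\tau)=\lfloor na/\tau\rfloor$ if $\tau>0$, with the floor taken coordinatewise, and put $v(a,0)=a$.

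\begin{definition}[Frames]\label{def:frame}
A \emph{frame} $F=(V,J)$ of depth $d$ consists of a $d\times n$ matrix $V$ and a set $J\subseteq[n]$, obtained by the following rules. The frame of depth $0$ has $J=[n]$ and $\ker V=\R^n$. Let $(V,J)$ be a frame of depth $d<20D$, let $a\in\cA$ and $\tau\in\cT(a)$, and let $V^+$ be $V$ with the additional row $v(a,\tau)$. If $\rho(\ker V^+,J,k)\ge e^{-h}$, then the \emph{extension by $(a,\tau)$} is the frame $(V^+,J^+)$ of depth $d+1$, where $J^+$ is the lexicographically first set $J'\subseteq J$ that maximizes
\[\log\rho(\ker V^+,J',k)+40Dh\cdot|J'|/n.\]
To a frame we associate the subspace
\[R=\operatorname{span}\{z\in\Z^J : Vz=0,\ \|z\|_1\le4k\}\]
and the numbers $\rho_F=\rho(\ker V,J,k)$ and $\rho_s=\rho(R,J,s)$.
\end{definition}

The subspace $R^+$ of an extension satisfies $R^+\subseteq R$, and it is orthogonal to $v(a,\tau)$. Each extension has at most $e^D(2n+1)^{4k}$ choices, so there are at most $e^{D^7}$ frames. The following proposition is proved in Appendix~\ref{app:frames}.

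\begin{prop}[Structure of frames]\label{prop:frames}
Every frame $F=(V,J)$ has the following properties.
\begin{enumerate}
\item $|J|\ge n/2$ and $\rho_F\ge e^{-h}$.
\item $\|\be_i\|_{\ker V,J,k}\le1/(r\log n)$ for all $i\in J$.
\item There are a set $I\subseteq J$ with $|I|\le r$ and a linear map $\alpha\colon\R^J\to\R^I$, with matrix entries in $\{0,\pm1\}$, such that $z-\alpha z\in R$ for all $z\in\R^J$.
\end{enumerate}
\end{prop}

We fix such a map $\alpha$ for each frame. The coset $z+R$ is determined by $\alpha z$, and $\|\alpha z\|_\infty\le\|z\|_1$. Hence
\begin{equation}\label{eq:cosets}
\text{the vectors $z\in\Z^J$ with $\|z\|_1\le2s_0$ lie in at most $n^r$ cosets of $R$.}
\end{equation}
Together with \eqref{eq:tail} and Lemma~\ref{lem:fourier}(a), this gives
\begin{equation}\label{eq:rho}
\rho_s\ge n^{-r}/2\ge e^{-\Lambda}\qquad\text{for all }s\le s_0.
\end{equation}

\begin{definition}[Typical pairs]
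Let $x,y\in\{0,1\}^n$ and $\sigma_i=1-2x_i$. The pair $(x,y)$ is \emph{typical} if the following holds for every frame $F=(V,J)$.
\begin{enumerate}
\item[(T1)] $\|\alpha(\sigma|_J)\|_\infty\le D^4\sqrt n$.
\item[(T2)] For every integer $s\in[s_0/2,s_0]$, every $a\in\cA$ and $Z\sim\mu^\sigma_{J,s}$,
\[\P[Z\in R]\ge(1-2/D)\rho_s\quad\text{and}\quad\P[Z\in R\text{ and }\ang{a,Z}<0]\le(1/2+1/D)\rho_s.\]
\item[(T3)] For every $\xi\in\{0\}\cup\{\pm\be_i:i\in J\}$ and $B\sim\mu^\sigma_{J,k}$,
\[\P[VB=V\xi]\ge(1-2/D)\rho_F\quad\text{and}\quad\big|\E\big[(-1)^{\ang{B,y}}1_{VB=0}\big]\big|\le2\rho_F/D.\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:typical}
A uniformly random pair $(x,y)$ is typical with probability at least $1-e^{-D^7}$.
\end{lemma}

\begin{proof}
There are at most $e^{D^7+2D}$ inequalities to check, so it suffices to show that each fails with probability at most $2e^{-D^8/2}$. For each coordinate in (T1), this is Hoeffding's inequality.

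For (T2), let $\mathcal Q\subseteq R$ be a fixed set, and consider $\varphi(\sigma)=\P[Z\in\mathcal Q]$. Outcomes with $N_i=0$ for some $i\in T$ contribute nothing to $\widehat\varphi(T)$. Hence Lemma~\ref{lem:fourier}(a) gives
\[|\widehat\varphi(T)|\le\E_\sigma\P[Z\in R\text{ and }T\subseteq\supp Z]\le\rho_s(s/n)^{|T|},\]
and Lemma~\ref{lem:conc} applies. For $\mathcal Q=R$, we have $\E\varphi\ge(1-1/D)\rho_s$ by Lemma~\ref{lem:fourier}(b). For $\mathcal Q=\{z\in R:\ang{a,z}<0\}$, we have $\E\varphi\le\rho_s/2$, because $Z$ and $-Z$ have the same distribution when $\sigma$ is random. This proves (T2). The first part of (T3) follows in the same way, using Proposition~\ref{prop:frames}(2) to bound the mean.

For the second part of (T3), fix $\sigma$ and view the expectation as a function of $((-1)^{y_i})_{i\in[n]}$. Its Fourier coefficient at $T$ is the probability that $VB=0$ and that $T$ is the set of odd coordinates of $B$. This is at most $\rho_F(k/n)^{|T|}$ by Lemma~\ref{lem:fourier}(a). For $T=\varnothing$, it is at most $\big((1+e^{-2k/n})/2\big)^{|J|}\le e^{-k/3}\le\rho_F/D$ by Proposition~\ref{prop:frames}(1). We conclude with Lemma~\ref{lem:conc}.
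\end{proof}

The heart of the proof is the following proposition.

\begin{prop}\label{prop:key}
Let $(x,y)$ be typical and $\sigma_i=1-2x_i$. Let $K\subseteq\{0,1\}^n$ be the set of Boolean solutions of a system of inequalities $\ang{a,\cdot}\le b_a$ with $a\in\cA$. Suppose that $\P[x+Z\in K]\ge e^{-D-2}$ for $Z\sim\mu^\sigma_{[n],s_0}$. Then there is a random vector $X\in\Z^n$ such that
\[\P[X\in K]=1-o(1)\qquad\text{and}\qquad\P[\ang{X,y}\text{ is odd}]=1/2+o(1).\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
Suppose that $|P|\ge e^{-D}4^n$, and write $K_y=\{x:(x,y)\in P\}$. Choose $(x,y)$ uniformly at random, and then $Z\sim\mu^\sigma_{[n],s_0}$. With probability at least $1-s_0^2/n\ge1/2$, no $N_i$ exceeds $1$. Given any such outcome of the $N_i$, the pair $(x+Z,y)$ is uniform. Hence $\P[x+Z\in K_y]\ge e^{-D}/2$ on average over $(x,y)$. By Lemma~\ref{lem:typical}, there is a typical pair for which this probability is at least $e^{-D-2}$. Proposition~\ref{prop:key} shows that $\ang{\cdot,y}$ takes both parities on $K_y$. So $\IP_n$ is not constant on $P$.
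\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider an $\OAT$ circuit with at most $2^{n^{1/70}}$ gates that computes $\IP_n$ or its negation. On a finite set, strict and negated inequalities can be rewritten as weak ones. So each AND gate accepts a set $P$ as in Theorem~\ref{thm:polytope}, and $\IP_n$ is constant on this set. The circuit therefore accepts at most a $2^{n^{1/70}}e^{-D}=o(1)$ fraction of all inputs. But $\IP_n$ takes each of its values on at least a quarter of the inputs, a contradiction. Negating an $\AOT$ circuit gives an $\OAT$ circuit of the same size, which settles the other case.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

Fix $x$, $y$, $\sigma$ and $K$ as in the proposition, and abbreviate $\mu_{J,s}=\mu^\sigma_{J,s}$. Call $w\in\Z^n$ \emph{outward} if $\sigma_iw_i\ge0$ for all $i$. Every sample from $\mu_{J,s}$ is outward. If $w$ and $z$ are outward and $x+w+z\in\{0,1\}^n$, then also $x+w\in\{0,1\}^n$.

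\subsection{Construction}

We call a frame $(V,J)$ of depth $d$ \emph{cheap} if $H(VB)\le d\log^{3/2}n$ for $B\sim\mu_{J,k}$.

\begin{definition}[States]
A \emph{state} $S=(F,s,w,\xi)$ consists of a cheap frame $F=(V,J)$, an integer $s\in[s_0/2,s_0]$, an outward vector $w$ and a vector $\xi\in\Z^J$. Its \emph{base} is $x+w$, and it is \emph{centred} if $\xi\in R$. For $Z\sim\mu_{J,s}$, put
\[f(S)=\P[Z\in\xi+R\text{ and }x+w+Z\in K],\qquad g(S)=\P[Z\in\xi+R].\]
If $F$ has depth $d$, then the \emph{value} of $S$ is
\[\Psi(S)=\log\frac{f(S)}{g(S)}+\frac{\log g(S)}{D^2}-\frac d{10}-10D\Big(1-\frac s{s_0}\Big).\]
We put $\Psi(S)=-\infty$ if $f(S)=0$.
\end{definition}

Let $\Psi^*$ be the supremum of all values. The state with $d=0$, $s=s_0$ and $w=\xi=0$ shows that $\Psi^*\ge-D-2$. None of the four terms of $\Psi$ is positive. Hence $\Psi^*\le0$, and every state with $\Psi(S)\ge\Psi^*-1$ satisfies
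\begin{equation}\label{eq:interior}
f(S)\ge e^{-D-3}g(S),\qquad d<20D,\qquad s\ge0.8s_0.
\end{equation}

Now fix a state $S=(F,s,w,\xi)$ with $\Psi(S)\ge\Psi^*-1/n$, and write $f=f(S)$ and $g=g(S)$. For an outward $u\in\Z^J$ and an integer $s'\in[s_0/2,s]$, consider the moved state
\[S(u,s')=(F,s',w+u,\xi-u).\]
Denote its two probabilities by $f(u,s')$ and $g(u,s')$. These are the probabilities of the two events defining $f$ and $g$, with $Z$ replaced by $u+Z'$ for $Z'\sim\mu_{J,s'}$. Since $\Psi(S(u,s'))\le\Psi(S)+1/n$, we have
\begin{equation}\label{eq:extremal}
f(u,s')\le f\cdot\Big(\frac{g(u,s')}{g}\Big)^{1-1/D^2}\exp\Big(\frac1n+\frac{10D(s-s')}{s_0}\Big).
\end{equation}

The next lemma says that $S$ is nearly centred. Otherwise, a push along the listed normals would increase its value.

\begin{lemma}\label{lem:push}
There are $L<D^8$ and $\xi_1,\dots,\xi_L\in\{\pm\be_i:i\in J\}$ such that $\xi_1+\dots+\xi_L\in\xi+R$.
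\end{lemma}

\begin{proof}
Let $\psi_0\in\R^I$ be orthogonal to $\alpha(R)$, with $\|\psi_0\|_1\le1$. Put $\psi=\alpha^{\mathsf T}\psi_0\in\R^J$. Then $\psi$ is orthogonal to $R$, and $\|\psi\|_\infty\le1$. We claim that $\ang{\psi,\xi}\le12D^3$.

For $i\in J$, change the mean of $N_i$ from $p=s/n$ to $p_i=pe^{\sigma_i\psi_i/s}$. The new distribution of $Z$ has density $\exp\big(\ang{\psi,z}/s-\sum_{i\in J}(p_i-p)\big)$ with respect to $\mu_{J,s}$. On $\xi+R$, this density equals a constant $c$. By (T1),
\[\sum_{i\in J}(p_i-p)\le\frac{\ang{\psi,\sigma}}n+\frac1s\le\frac{D^4}{\sqrt n}+\frac1s\le\frac2s,\]
so $\log c\ge(\ang{\psi,\xi}-2)/s$.

Since $p_i\ge(s-1)/n$, the new distribution is that of $U+Z'$, where $Z'\sim\mu_{J,s-1}$ and $U\in\Z^J$ is an independent outward vector. Therefore $\E f(U,s-1)=cf$ and $\E g(U,s-1)=cg$. Averaging \eqref{eq:extremal} and using Jensen's inequality, we obtain $c\le c^{1-1/D^2}e^{11D/s_0}$. Thus $\log c\le11D^3/s_0$, and the claim follows.

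We have $\ang{\psi,\xi}=\ang{\psi_0,\alpha\xi}$. By duality, the claim gives a vector $\zeta\in\alpha(R)$ with $\|\alpha\xi-\zeta\|_\infty\le12D^3$. By the definition of $R$, the space $\alpha(R)$ has a basis of at most $r$ integer vectors, each of $\ell_1$-norm at most $4kr$. Rounding the coefficients of $\zeta$ in this basis gives an integer vector $\zeta'\in\alpha(R)$ with
\[\|\alpha\xi-\zeta'\|_1\le12D^3r+4kr^2<D^8.\]
Proposition~\ref{prop:frames}(3) shows that $\alpha(R)\subseteq R$, and hence that $\alpha\xi-\zeta'\in\xi+R$. It remains to write $\alpha\xi-\zeta'\in\Z^J$ as a sum of signed unit vectors.
\end{proof}

We now define the second perturbation, which makes the state exactly centred.

\begin{definition}\label{def:W}
Put $\xi_0=0$. For $l=0,\dots,L$, independently sample $W_l$ from $\mu_{J,k}$ conditioned on $VW_l=V\xi_l$ and $\|W_l\|_1\le2k$. Let $W$ be the sum $W_0+\dots+W_L$ conditioned on having all its entries in $\{0,\pm1\}$. Finally, put $X=x+w+W$.
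\end{definition}

\begin{lemma}\label{lem:W}
The vector $W$ is well defined and outward, and it always lies in $\xi+R$. Moreover, $\ang{W,y}$ is odd with probability $1/2+o(1)$, and $\P[T\subseteq\supp W]\le(4D^{13}/n)^{|T|}$ for all $T\subseteq[n]$.
\end{lemma}

\begin{proof}
By (T3) and \eqref{eq:tail}, the event on which $W_l$ is conditioned has probability at least $(1-2/D)\rho_F-e^{-k/3}\ge\rho_F/2$. The vector $W_l-\xi_l\in\Z^J$ lies in $\ker V$ and has $\ell_1$-norm at most $4k$, so it lies in $R$. Thus $W'=W_0+\dots+W_L$ lies in $\xi+R$.

Lemma~\ref{lem:fourier}(a) gives $\P[|W_l|\ge T]\le(2k/n)^{\|T\|_1}$ for all $T\in\Z^n_{\ge0}$. There are at most $(L+1)^{\|T\|_1}$ ways to split $T$ into $L+1$ nonnegative integer vectors, so
\[\P[|W'|\ge T]\le(2D^{13}/n)^{\|T\|_1}.\]
Taking $T=2\be_i$, we see that $W'$ has an entry outside $\{0,\pm1\}$ with probability at most $4D^{26}/n=o(1)$. This shows that $W$ is well defined, and it gives the bound on $\supp W$.

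By (T3) and \eqref{eq:tail}, we have $|\E(-1)^{\ang{W_0,y}}|=O(1/D)$. By independence, the same bound holds for $W'$. The last conditioning changes probabilities by only $o(1)$.
\end{proof}

\subsection{Analysis}

We show that the correction $W$ hardly changes the value, and that a centred state of nearly maximal value has its base in $K$.

\subsubsection{The correction preserves the value}

\begin{lemma}\label{lem:preserve}
With probability $1-o(1)$, we have $\Psi(S(W,s))\ge\Psi^*-1/4$.
\end{lemma}

\begin{proof}
Put $s_1=D^{27}$ and $s'=s-s_1$, and let $U\sim\mu_{J,s_1}$ be independent of $W$. By Lemmas~\ref{lem:hide} and~\ref{lem:W}, the total variation distance between $W+U$ and $U$ is $o(1)$. For every outward $u\in\Z^J$, we have
\[f(u,s)=\E f(u+U,s')\qquad\text{and}\qquad g(u,s)=\E g(u+U,s').\]

We first consider $g$. By Lemma~\ref{lem:fourier}(a),(c) and \eqref{eq:rho}, every $u$ satisfies
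\begin{equation}\label{eq:gbound}
g(u,s')\le\rho_{s'}\le\rho_s e^{\Lambda s_1/s}=(1+o(1))\rho_s.
\end{equation}
Consequently,
\[g=\E g(U,s')=\E g(W+U,s')+o(\rho_s)=\E g(W,s)+o(\rho_s).\]
The state $S(W,s)$ is always centred. So $g(W,s)=(1-o(1))\rho_s$ by (T2) and Lemma~\ref{lem:fourier}(a). It follows that $g=(1+o(1))\rho_s$.

Now \eqref{eq:extremal} and \eqref{eq:gbound} give $0\le f(u,s')\le(1+o(1))f$ for every $u$. As before, this implies
\[\E f(W,s)=\E f(W+U,s')=\E f(U,s')+o(f)=(1+o(1))f.\]
It also implies that $f(W,s)\le(1+o(1))f$ for every outcome of $W$. By Markov's inequality, $f(W,s)\ge0.9f$ with probability $1-o(1)$. In that event, $\Psi(S(W,s))\ge\Psi(S)+\log0.9-o(1)\ge\Psi^*-1/4$.
\end{proof}

\subsubsection{Recording a hyperplane}

For the rest of the analysis, $F$ and $S$ denote arbitrary frames and states. The weights of a gate may be huge, so its normal has to be rounded. The next lemma finds a precision that is coarse enough to keep the frame cheap, and fine enough to decide the gate on almost all outcomes.

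\begin{lemma}\label{lem:record}
Let $F=(V,J)$ be a cheap frame of depth $d<20D$, and let $a\in\cA$. There is a $\tau\in\cT(a)$ such that the extension of $F$ by $(a,\tau)$ exists and is cheap. Moreover, if $\tau>0$, then for all $s\in[s_0/2,s_0]$ and $Z\sim\mu_{J,s}$,
\begin{equation}\label{eq:window}
\P[Z\in R\text{ and }0\le\ang{a,Z}\le\tau/2]=o(\rho_s).
\end{equation}
\end{lemma}

\begin{proof}
Let $B\sim\mu_{J,k}$, and let $B'$ be a conditionally independent copy of $B$ given $VB$. In particular, $VB'=VB$. Put $\Delta=|\ang{a,B-B'}|$, and call a vector \emph{short} if its $\ell_1$-norm is at most $2k$. Except with probability $2e^{-k/3}$, both $B$ and $B'$ are short, and then $\Delta\in\cT(a)$. Let $\tau$ be the least element of $\cT(a)$ with $\P[\Delta>\tau]\le1/k$. If $\tau>0$, then minimality gives
\begin{equation}\label{eq:spread}
\P[\Delta\ge\tau]\ge1/k-2e^{-k/3}\ge1/(2k).
\end{equation}

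We first bound the entropy that $v=v(a,\tau)$ adds. Let $\mathcal G$ be the event that $\Delta\le\tau$ and that both $B$ and $B'$ are short. On $\mathcal G$, the number $\ang{v,B-B'}$ is an integer in $[-2n,2n]$. Given $B'$, we can therefore describe $\ang{v,B}$ as follows. We state $\|B\|_1$ and whether $\mathcal G$ holds. If it holds, we state this integer. If not, we state $B$, for which there are at most $n^{\|B\|_1}$ options. Since $\E[\|B\|_11_{\mathcal G^c}]=O(1)$, we obtain
\[H(\ang{v,B}\mid VB)=H(\ang{v,B}\mid VB,B')\le H(\ang{v,B}\mid B')=O(\log n).\]
Thus $H(V^+B)\le(d+1)\log^{3/2}n\le h$. Some value of $V^+B$ then has probability at least $e^{-h}$. By Lemma~\ref{lem:fourier}(a), we get $\rho(\ker V^+,J,k)\ge e^{-h}$, so the extension exists. Passing from $J$ to $J^+$ removes an independent summand from $V^+B$, which cannot increase its entropy. So the extension is cheap.

Now suppose that $\tau>0$. Put $M=\lfloor s/k\rfloor$, and write $Z=B_0+B_1+\dots+B_M$ with independent $B_1,\dots,B_M\sim\mu_{J,k}$ and $B_0\sim\mu_{J,s-Mk}$. We condition on the data $\mathcal D=(B_0,VB_1,\dots,VB_M)$. The summands remain independent. Let $Q_l$ be the value of $Q(\ang{a,B_l},\tau/2)$ under the conditional distribution given $VB_l$.

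Two conditionally independent copies of $\ang{a,B_l}$ are within $\tau/2$ of each other with probability at least $Q_l^2$. Hence \eqref{eq:spread} gives $\E[1-Q_l]\ge1/(4k)$. The $Q_l$ are independent. By the Chernoff bound, $\sum_l(1-Q_l)\ge M/(8k)$ except with probability $e^{-M/(32k)}$. Outside this exceptional event, Theorem~\ref{thm:KR} gives
\[\P[0\le\ang{a,Z}\le\tau/2\mid\mathcal D]=O\big(\sqrt{k/M}\big)=o(1).\]

Let $\mathcal G'$ be the event that there are short vectors $z_1,\dots,z_M\in\Z^J$ with $Vz_l=VB_l$ and $B_0+z_1+\dots+z_M\in R$. This event is determined by $\mathcal D$. If $B_l$ and $z_l$ are short and $Vz_l=VB_l$, then $B_l-z_l\in R$. So $\mathcal G'$ agrees with the event $Z\in R$ whenever $B_1,\dots,B_M$ are all short. In particular, $\P[\mathcal G']\le\rho_s+Me^{-k/3}$. The probability in \eqref{eq:window} is therefore at most
\[o(1)\cdot\P[\mathcal G']+e^{-M/(32k)}+Me^{-k/3},\]
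which is $o(\rho_s)$ by \eqref{eq:rho}.
\end{proof}

\subsubsection{The base lies in $K$}

\begin{lemma}\label{lem:base}
If $S=(F,s,w,\xi)$ is a centred state with $\Psi(S)\ge\Psi^*-1/4$, then $x+w\in K$.
\end{lemma}

\begin{proof}
Write $f=f(S)$ and $g=g(S)$, and let $Z\sim\mu_{J,s}$. We have $g=(1-o(1))\rho_s$ by (T2) and Lemma~\ref{lem:fourier}(a). Hence $f\ge e^{-\Lambda-D-4}$ by \eqref{eq:rho} and \eqref{eq:interior}. Since $f>0$, the base $x+w$ lies in $\{0,1\}^n$. Suppose that it violates an inequality $\ang{a,\cdot}\le b_a$ of $K$. Then
\begin{equation}\label{eq:halfspace}
x+w+z\in K\quad\text{implies}\quad\ang{a,z}<0.
\end{equation}
Let $F^+=(V^+,J^+)$ be the extension of $F$ by $(a,\tau)$ given by Lemma~\ref{lem:record}, and let $R^+$ be its subspace.

Partition the outcomes of $Z$ into \emph{atoms}, according to the restriction $u=Z|_{J\setminus J^+}$ and the coset $\xi^++R^+$ that contains $Z|_{J^+}$. Each atom $\omega$ defines a state $S_\omega=(F^+,s,w+u,\xi^+)$. Writing $p_\omega=\P[Z|_{J\setminus J^+}=u]$, we have
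\[\P[Z\in\omega]=p_\omega\,g(S_\omega)\qquad\text{and}\qquad\P[Z\in\omega\text{ and }x+w+Z\in K]=p_\omega f(S_\omega).\]
Call an atom \emph{useful} if it contains an outcome $z\in R$ with $\|z\|_1\le2s_0$ and $x+w+z\in K$. Two outcomes in the same atom differ by an element of $R^+\subseteq R$, so useful atoms are contained in $R$.

We claim that the useful atoms have total probability at most $(1/2+o(1))g$. Suppose that $\|Z\|_1\le2s_0$ and that $Z$ lies in a useful atom, with $z$ as above. Then $Z-z$ is orthogonal to $v(a,\tau)$. If $\tau=0$, then $\ang{a,Z}=\ang{a,z}<0$ by \eqref{eq:halfspace}. If $\tau>0$, then
\[\ang{a,Z}\le\ang{a,z}+\frac\tau n\|Z-z\|_1<\frac\tau2.\]
The claim now follows from (T2), \eqref{eq:window} and \eqref{eq:tail}.

By \eqref{eq:cosets} for $F^+$, there are at most $n^r\le e^\Lambda$ useful atoms for each $u$. So the useful atoms with $g(S_\omega)<e^{-3\Lambda}$ have total probability at most $e^{-2\Lambda}=o(f)$. Summing over the other useful atoms, and using \eqref{eq:tail} once more, we get
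\[\sum_\omega p_\omega f(S_\omega)\ge(1-o(1))f\qquad\text{and}\qquad\sum_\omega p_\omega\,g(S_\omega)\le(1/2+o(1))g.\]
Hence some atom has $g(S_\omega)\ge e^{-3\Lambda}$ and $f(S_\omega)/g(S_\omega)\ge(2-o(1))f/g$. Its state satisfies
\[\Psi(S_\omega)\ge\Psi(S)+\log2-\frac{3\Lambda}{D^2}-\frac1{10}-o(1)>\Psi(S)+\frac12>\Psi^*,\]
a contradiction.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $X=x+w+W$ be as in Definition~\ref{def:W}. It is the base of the state $S(W,s)$, which is centred by Lemma~\ref{lem:W}. With probability $1-o(1)$, this state has value at least $\Psi^*-1/4$, by Lemma~\ref{lem:preserve}. In that event, $X\in K$ by Lemma~\ref{lem:base}. Finally, $x+w$ is fixed, so Lemma~\ref{lem:W} shows that $\ang{X,y}$ is odd with probability $1/2+o(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} J. Alman, T. M. Chan and R. Williams, Polynomial representations of threshold functions and algorithmic applications, \emph{Proc. FOCS}, 2016.

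\bibitem{Bang} T. Bang, A solution of the ``plank problem'', \emph{Proc. Amer. Math. Soc.} 2 (1951), 990--993.

\bibitem{DPR} M. DiCicco, V. Podolskii and D. Reichman, Nearest neighbor complexity and Boolean circuits, \emph{Proc. ITCS}, 2025.

\bibitem{For} J. Forster, M. Krause, S. V. Lokam, R. Mubarakzjanov, N. Schmitt and H. U. Simon, Relations between communication complexity, linear arrangements, and computational complexity, \emph{Proc. FSTTCS}, 2001.

\bibitem{HMPST} A. Hajnal, W. Maass, P. Pudl\'ak, M. Szegedy and G. Tur\'an, Threshold circuits of bounded depth, \emph{J. Comput. System Sci.} 46 (1993).

\bibitem{Hal} G. Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, \emph{Period. Math. Hungar.} 8 (1977).

\bibitem{HP} K. A. Hansen and V. V. Podolskii, Polynomial threshold functions and Boolean threshold circuits, \emph{Inform. and Comput.} 240 (2015).

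\bibitem{Has} J. H{\aa}stad, Almost optimal lower bounds for small depth circuits, \emph{Proc. STOC}, 1986.

\bibitem{Jer} R. G. Jeroslow, On defining sets of vertices of the hypercube by linear inequalities, \emph{Discrete Math.} 11 (1975).

\bibitem{Kane} D. M. Kane, The average sensitivity of an intersection of half spaces, \emph{Proc. STOC}, 2014.

\bibitem{KW} D. M. Kane and R. Williams, Super-linear gate and super-quadratic wire lower bounds for depth-two and depth-three threshold circuits, \emph{Proc. STOC}, 2016.

\bibitem{Klein} O. Klein, Slicing all edges of an $n$-cube requires $n^{2/3}$ hyperplanes, \emph{Proc. FOCS}, 2023.

\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, arXiv preprint, 2022.

\bibitem{MW} C. D. Murray and R. Williams, Circuit lower bounds for nondeterministic quasi-polytime: an easy witness lemma for NP and NQP, \emph{Proc. STOC}, 2018.

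\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{PPZ} R. Paturi, P. Pudl\'ak and F. Zane, Satisfiability coding lemma, \emph{Proc. FOCS}, 1997.

\bibitem{Rog} B. A. Rogozin, An estimate for concentration functions, \emph{Theory Probab. Appl.} 6 (1961).

\bibitem{SX} L. Sauermann and Z. Xu, Improved lower bound for hypercube edge slicing, arXiv preprint, October 2025.

\bibitem{TV} T. Tao and V. Vu, Inverse Littlewood--Offord theorems and the condition number of random discrete matrices, \emph{Ann. of Math.} 169 (2009).

\bibitem{TuV} G. Tur\'an and F. Vatan, Linear decision lists and partitioning algorithms for the construction of neural networks, in \emph{Foundations of Computational Mathematics}, Springer, 1997.

\bibitem{YY} G. Yehuda and A. Yehudayoff, Slicing the hypercube is not easy, arXiv preprint, 2021.

\bibitem{slice} Slicing the hypercube requires $n^{1-o(1)}$ hyperplanes, arXiv:2612.14138, 2026.

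\end{thebibliography}

\appendix

\section{Proofs of probabilistic lemmas}\label{app:prob}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
Put $p=s/n$. For $z\in\Z^n$, the integral $\int_Ge^{\ii\ang{\theta,z}}\,d\theta$ equals $1$ if $z\in R$, and $0$ otherwise. Hence
\begin{equation}\label{eq:inversion}
\P[Z\in\xi+R]=\int_Ge^{-\ii\ang{\theta,\xi}}\prod_{i\in J}e^{-p(1-\cos\theta_i)}e^{\ii p\sigma_i\sin\theta_i}\,d\theta.
\end{equation}
Taking absolute values proves (a) for $T=0$. For general $T$, we may assume that $T\in\Z^J$. Since $\P[N_i=t+m]\le p^t\,\P[N_i=m]$ for all integers $t,m\ge0$, the probability in (a) is at most
\[p^{\|T\|_1}\,\P\Big[Z+\sum_i\sigma_iT_i\be_i\in\xi+R\Big]\le p^{\|T\|_1}\rho.\]

Averaging \eqref{eq:inversion} over $\sigma$ replaces the last factors by $\prod_{i\in J}\cos(p\sin\theta_i)$, which lies in $[1-np^2,1]$. Taking real parts, and using $1-\cos t=\frac12|1-e^{\ii t}|^2$, we obtain (b). Part (c) is Jensen's inequality for the concave function $t\mapsto t^{s'/s}$.
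\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Put $t=D^8$, so that $ts_0^2/n\le D^{-4}$. The hypercontractive inequality \cite[Chapter~9]{OD} gives
\[\|\varphi-\E\varphi\|_t^2\le\sum_{T\ne\varnothing}(t-1)^{|T|}\widehat\varphi(T)^2\le\rho^2\big((1+ts_0^2/n^2)^n-1\big)\le2\rho^2D^{-4}.\]
By Markov's inequality, $\P[|\varphi-\E\varphi|>\rho/D]\le(\sqrt2/D)^t\le e^{-t}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
Put $p=s/n$. For a fixed outcome $w$ of $W$, the density of $w+U$ with respect to $U$ is $\prod_{i\in\supp w}N_i/p$. We have $\E[N_i/p]=1$ and $\E[(N_i/p)^2]=1+1/p$. Let $W'$ be an independent copy of $W$. The density of $W+U$ with respect to $U$ then has second moment
\[\E(1+1/p)^{|\supp W\cap\supp W'|}=\sum_{T\subseteq[n]}p^{-|T|}\,\P[T\subseteq\supp W]^2\le\Big(1+\frac{m^2}{n^2p}\Big)^n\le e^{m^2/s}.\]
The lemma follows from the Cauchy--Schwarz inequality.
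\end{proof}

\section{Proof of the structure of frames}\label{app:frames}

\begin{proof}[Proof of Proposition~\ref{prop:frames}]
For the frame of depth $0$, we have $G=\{0\}$ and $R=\R^n$, and all three properties hold with $I=\varnothing$. Now let $(V,J)$ be an extension of $(V^-,J^-)$. Write $\rho(J')=\rho(\ker V,J',k)$ and $\|\cdot\|=\|\cdot\|_{\ker V,J,k}$.

For (1), note that $1\ge\rho(J)\ge\rho(J^-)\ge e^{-h}$. Comparing $J$ with $J^-$ in the maximization of Definition~\ref{def:frame} gives $40Dh|J^-\setminus J|/n\le h$. So each of the at most $20D$ extensions removes at most $n/(40D)$ coordinates, and $|J|\ge n/2$.

For (2), compare $J$ with $J\setminus\{i\}$. With $\theta$ distributed as in the definition of $\|\cdot\|$, Jensen's inequality gives
\[\frac{40Dh}n\ge\log\frac{\rho(J\setminus\{i\})}{\rho(J)}=\log\E\,e^{(k/n)(1-\cos\theta_i)}\ge\frac k{2n}\|\be_i\|^2.\]
Thus $\|\be_i\|^2\le80Dh/k\le(r\log n)^{-2}$.

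For (3), call a set $I\subseteq J$ \emph{dissociated} if the vectors $V\xi$ are distinct for all $\xi\in\{0,1\}^I$. Suppose that $I$ is dissociated and $|I|=r$. By (2) and the triangle inequality, each $\xi\in\{0,1\}^I$ has $\|\xi\|\le1/\log n$. Choose $\sigma$ uniformly at random, and then $B\sim\mu^\sigma_{J,k}$. By Lemma~\ref{lem:fourier}(b), each of the $2^r$ disjoint events $VB=V\xi$ has probability at least $e^{-h}/2$. This is impossible, because $2^r>2e^h$.

Hence a maximal dissociated set $I$ has fewer than $r$ elements. By maximality, for each $i\in J$ there is an $\alpha_i\in\{0,\pm1\}^I$ with $V\be_i=V\alpha_i$. Since $\|\be_i-\alpha_i\|_1\le r\le4k$, we have $\be_i-\alpha_i\in R$. The linear map with $\alpha\be_i=\alpha_i$ therefore satisfies (3).
\end{proof}

\end{document}
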